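\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\cB}{\mathcal B}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}

\title{Sharp Hessian estimates for the special Lagrangian equation by transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
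The Hessian of a solution to the special Lagrangian equation with critical or supercritical phase is bounded in the interior by $C\exp(C\|Du\|_{L^\infty})$, with $C$ depending only on the dimension. The linear exponent is optimal. It replaces the powers $2n-4$ and $2n-2$ of Wang-Yuan, and answers a question of Mooney-Shankar about the critical phase. The same bound holds for convex solutions of any phase.
\end{abstract}

\section{Introduction}

\noindent\textbf{The sharp estimate for minimal hypersurfaces}

Bombieri-De Giorgi-Miranda \cite{BDM69} bounded the slope of a minimal graph of height $M$ over the unit ball by $C\exp(CM)$; Trudinger \cite{T72} later shortened the proof. An example of Finn \cite{F63} shows that the exponent cannot grow more slowly than $M$.

\head{Which exponent for special Lagrangian graphs?}

If $u$ solves the special Lagrangian equation \eqref{slag}, then $(x,Du)$ is a minimal graph of codimension $n$ \cite{HL82}. Its height is $M=\|Du\|_{L^\infty}$ and its slope is $D^2u$. One looks for the least $\gamma$ such that $|D^2u(0)|\le C\exp(CM^\gamma)$.

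In dimension two, Warren-Yuan \cite{WY09b} found $\gamma=1$ for each fixed nonzero phase. In dimension three, they found $\gamma=3$ at the critical phase \cite{WY09a}. Chen-Warren-Yuan \cite{CWY09} treated convex solutions. For all $n\ge3$, Wang-Yuan \cite{WY14} obtained $\gamma=2n-4$ at the critical phase, and $\gamma=2n-2$ uniformly over critical and supercritical phases. Shankar \cite{S24} reproved the existence of these bounds by doubling and compactness, which gives no rate.

Two later works rotate the graph to one of bounded slope. Ding \cite{D19} obtained $\gamma=n$ for a class containing the convex solutions, by a method that also applies to a fixed supercritical phase. Mooney-Shankar \cite{MSh25} obtained $\gamma=1$ for a class of semi-convex solutions with subcritical phase, and gave examples showing that $\gamma<1$ is impossible. Rotation needs a lower bound for the Hessian, and this bound is lost as the phase becomes critical. Mooney-Shankar asked whether the dependence is still linear exponential there.

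\head{Main result of this paper}

We prove that $\gamma=1$ in every dimension and for every critical or supercritical phase, with constants independent of the phase. We also obtain $\gamma=1$ for convex solutions, and an explicit form of Shankar's estimate for semi-convex solutions with a Jacobi inequality. Thus each of the three estimates in \cite{S24} receives a rate, and in the first two cases the rate is optimal.

\head{A transport approach}

Here is an outline. Where the Hessian is very large, the graph is almost tangent to a vertical direction. We slide a unit piece of the graph along this direction. The Jacobi inequality shows that the logarithm of the slope drops, on average, at a bounded rate. The piece cannot travel farther than the height $M$, so the logarithm was at most $CM$ at the start.

\head{New ideas to reach the linear exponent}

First, the direction must stay fixed over a distance $M$. We strengthen the Jacobi inequality of \cite{WY14} so that it controls each of the largest $n-2$ eigenvalues. It also shows that the top eigenspace hardly turns when there is a large gap among these eigenvalues.

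Second, the cost of a unit step must not depend on $M$. We have no such bound for the volume of a unit piece, since the graph may have many sheets. However, the cutoff in $x$ only sees the volume weighted by $\tr g^{-1}$, and we bound this by a dimensional constant. The unweighted volume enters as a transport term in the level variable.

Third, there may be no gap, with all $n-2$ eigenvalues very large. We then compress the graph vertically by the factor $M$. The new graph is not minimal, but it still has a Sobolev inequality, and an iteration finishes this case.

Our proof uses integration. It does not give a pointwise argument in the sense of \cite{S24}.

\section{Statement of results}

Let $\la_1\ge\dots\ge\la_n$ be the eigenvalues of $D^2u$. The special Lagrangian equation with constant phase $\Theta$ is
\begin{equation}\label{slag}
\sum_{i=1}^n\arctan\la_i=\Theta .
\end{equation}
The phase is critical if $|\Theta|=(n-2)\pi/2$, and supercritical if $|\Theta|$ is larger.

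\begin{thm}[Critical and supercritical phases]\label{thm:main}
Let $n\ge2$, and let $u$ be a smooth solution of \eqref{slag} on $B_R(0)\subset\re^n$ with $|\Theta|\ge(n-2)\pi/2$. Then
\begin{equation}\label{main}
|D^2u(0)|\le C(n)\exp\Big(C(n)\,\frac{\|Du\|_{L^\infty(B_R(0))}}{R}\Big),
\end{equation}
and also $|D^2u(0)|\le C(n)\exp\big(C(n)R^{-2}\osc_{B_R(0)}u\big)$.
\end{thm}

For $n=3$, this includes the equation $\sigma_2(D^2u)=1$, where the exponent in \cite{WY14} is quadratic.

Let $g$ be the induced metric on $(x,Du)$. As in \cite{S24}, a positive smooth function $a$ of the Hessian has a \emph{Jacobi inequality} if $\Delta_ga\ge2|\na_ga|^2/a$ along the solution.

\begin{thm}[Convex and semi-convex solutions]\label{thm:cvx}
Let $u$ be a smooth solution of \eqref{slag} on $B_R(0)$ with any phase, and let $M=1+\|Du\|_{L^\infty(B_R(0))}/R$. If $D^2u\ge-KI$ with $K\ge0$, and $a$ has a Jacobi inequality, then
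$$
a(D^2u(0))\le e^{CM}\max_{|H|\le CM}a(H),\qquad C=C(n,K).
$$
In particular, \eqref{main} holds for convex solutions.
\end{thm}

The proof of Theorem \ref{thm:cvx} follows the rotation and chain of balls scheme of \cite{D19,MSh25}. We only add a way to choose a chain of length $CM$. The main work is Theorem \ref{thm:main}.

\begin{rem}[The exponent is optimal]
We recall the construction in \cite[Theorem 1.3]{MSh25}. For $0<\ep<1$ and $|x_2|<1$, let
$$w(x_1,x_2)=\sup_{s\in\re}\,(sx_1-\ep\cosh s\cos x_2).$$
At the maximizer, $x_1=\ep\sinh s\cos x_2$ and $Dw=(s,\ \ep\cosh s\sin x_2)$. Hence $w$ is convex, $\det D^2w=1$, $w_{11}(0)=1/\ep$, and $|Dw|\le\ln(1/\ep)+C$ on $B_1$. Given $n\ge3$ and $(n-2)\pi/2\le\Theta<n\pi/2$, put $\beta=(n\pi/2-\Theta)/2$. Then
$$
u=\frac{w(x_1,x_2)}{\sin\beta}+\frac{\cot\beta}{2}(x_1^2+x_2^2)+\frac12\cot\Big(\frac{\beta}{n-2}\Big)\sum_{i\ge3}x_i^2
$$
is a convex solution of \eqref{slag}. It has $|D^2u(0)|\ge1/\ep$ and $\|Du\|_{L^\infty(B_1)}\le C(n,\Theta)(1+\ln(1/\ep))$. So the linear exponent is attained at every one of these phases.
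\end{rem}

\begin{rem}
The range of phases in Theorem \ref{thm:main} is also optimal, because of the singular subcritical solutions in \cite{NV10,WY13}. We do not determine the best constant in the exponent.
\end{rem}

\section{Preliminaries}

\noindent\textbf{1. Notation.} We write $B_r=B_r(0)$ and $y=Du(x)$. The positive constants $C,c$ depend only on $n$ unless we say otherwise. Until Section \ref{sec:proof}, $u$ is a smooth solution of \eqref{slag} with
$$
n\ge3,\qquad m:=n-2,\qquad \Theta=m\pi/2+\delta,\qquad\delta\ge0 .
$$
Define angles $0<\al_1\le\dots\le\al_n<\pi$ by $\la_i=\cot\al_i$, and let
$$
b_i=\ln\sqrt{1+\la_i^2}=-\ln\sin\al_i,\qquad b=b_1+\dots+b_m .
$$
The subscripts on $\la_i,\al_i,b_i$ are not derivatives. Equation \eqref{slag} becomes
\begin{equation}\label{angles}
\al_1+\dots+\al_n=\pi-\delta .
\end{equation}
Thus $\al_m\le\pi/3$ and $\al_{n-1}+\al_n<\pi$. So $\la_m\ge1/\sqrt3$, $\la_{n-1}>|\la_n|$ or $\la_{n-1}=\la_n>0$, and $b_1\ge\dots\ge b_n\ge0$.

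\head{2. The $n-1$ convexity.} Let $\Gamma$ be the set of symmetric matrices with $\sigma_k\ge0$ for $1\le k\le n-1$. By \cite[Lemma 2.1]{WY14}, $D^2u\in\Gamma$. We use the following standard facts \cite{TW99}. The set $\Gamma$ is a convex cone containing the nonnegative matrices. The Newton tensors $T_0=I$, $T_k=\sigma_kI-T_{k-1}H$ of $H\in\Gamma$ satisfy $0\le T_k\le(n-k)\sigma_kI$ for $k\le m$. For $H=D^2u$, we have $k\sigma_k=\operatorname{div}(T_{k-1}Du)$.

\head{3. The metric and the weighted volume.} Let $g=I+(D^2u)^2$, $V=\sqrt{\det g}$ and $dv=Vdx$. We write $\na$ for the $g$-gradient and measure it with $g$. The graph is minimal, so the functions $x_i,y_i$ are harmonic and $\Delta_g=g^{ij}\pd_{ij}$. Set
$$\mu=V\tr g^{-1}.$$
Then $|\na\eta|^2V\le|D\eta|^2\mu$ for any function $\eta$. Since $e^b=V\sin\al_{n-1}\sin\al_n$, we have
\begin{equation}\label{eb}
e^b\le\mu\le nV .
\end{equation}
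Multiply $\sum_j\prod_{l\ne j}(1+i\la_l)$ by $e^{-i\Theta}$ and take real parts. This gives the conformality identity of \cite{WY14}:
\begin{equation}\label{conf}
\mu=\sum_{k=0}^{n-1}(n-k)\cos\Big(\Theta-\frac{k\pi}2\Big)\sigma_k\le n\sum_{k=0}^m\sigma_k+\delta\sigma_{n-1}.
\end{equation}

\head{4. Almost critical solutions.} In Sections \ref{sec:small}--\ref{sec:top}, and in the rest of this section, we assume for some $A\ge2$ that
\begin{equation}\label{H}\tag{H}
u\text{ is defined on }B_8,\qquad Du(0)=0,\qquad|Du|\le A,\qquad0\le\delta\le A^{-n}.
\end{equation}
Integration by parts gives $k\int\eta\sigma_k\,dx\le CA\int|D\eta|\sigma_{k-1}\,dx$ for cutoffs $\eta$ and $1\le k\le n-1$. Hence
\begin{equation}\label{mass}
\int_{B_7}\sigma_k\,dx\le CA^k\quad(k\le n-1),\qquad\int_{B_7}\delta\sigma_{n-1}\,dx\le\frac CA,\qquad\int_{B_7}\mu\,dx\le CA^m .
\end{equation}
Also $\frac12\Delta_g|y|^2=\sum\cos^2\al_i\ge\frac14$. Testing with $\vp^2$, where $\vp$ is Lipschitz with compact support, gives the first inequality below. The second then follows from \eqref{mass}:
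\begin{equation}\label{poin}
\int\vp^2dv\le64A^2\int|\na\vp|^2dv,\qquad v(B_6)\le CA^n .
\end{equation}

\head{5. Compressed graphs.} For $1\le\rho\le A$, a tilde refers to the graph $(x,y/\rho)$. Its metric is $\tilde g=I+\rho^{-2}(D^2u)^2$, and $d\tilde v=\tilde Vdx$. We have $|\sigma_k|\le C\rho^k\tilde V$ and $\delta\rho\le1$. With \eqref{conf}, this gives the last of the inequalities
\begin{equation}\label{comp1}
\tilde g^{-1}\le\rho^2g^{-1},\qquad V\le\rho^n\tilde V,\qquad\mu\le C\rho^m\tilde V .
\end{equation}
In the other direction,
\begin{equation}\label{comp2}
\tilde V\le C\rho^{-m}(\mu+\rho^{-2}V)\le C\rho^{-m}V\qquad\text{on }\{b_m\ge\ln\rho\}.
\end{equation}
Indeed, on this set the quotient $(1+\la_i^2/\rho^2)/(1+\la_i^2)$ is at most $2\rho^{-2}$ for $i\le m$. For $i=n-1,n$ it is at most $(1+\la_n^2)^{-1}+\rho^{-2}$.

\begin{lemma}\label{lem:sob}
Let $\kappa=n/(n-2)$. For Lipschitz $\vp$ with compact support in $B_8$, and $C$ independent of $\rho$,
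$$\Big(\int|\vp|^{2\kappa}d\tilde v\Big)^{1/\kappa}\le C\int|\tilde\na\vp|^2d\tilde v .$$
\end{lemma}

\begin{proof}
Let $\tilde\sigma_k=\rho^{-k}\sigma_k$. By \eqref{angles}, $\al_n\ge2/n$, so $\la_n\le C$. Thus either $\tilde\sigma_n\le0$, or $0<\tilde\sigma_n\le C\tilde\sigma_{n-1}$. In both cases,
$$
\tilde V=|\det(I+iD^2u/\rho)|\le\sum_{k=0}^n|\tilde\sigma_k|\le C\sum_{k=0}^{n-1}\tilde\sigma_k-\tilde\sigma_n .
$$
The right side times $dx$ is the pullback of an $n$-form $\Omega$ on $\re^{2n}$ with constant coefficients depending only on $n$. Let $\Sigma$ be a compact piece of the compressed graph with smooth boundary. By Federer-Fleming \cite{FF60}, $\pd\Sigma$ bounds an integral current $S$ of mass at most $C|\pd\Sigma|^{n/(n-1)}$. Since $\Omega$ is exact,
$$|\Sigma|\le\int_\Sigma\Omega=\int_S\Omega\le C|\pd\Sigma|^{n/(n-1)}.$$
The coarea formula gives the $L^1$ Sobolev inequality. Applying it to $|\vp|^{2(n-1)/(n-2)}$ gives the lemma.
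\end{proof}

\section{A Jacobi inequality for \texorpdfstring{$n-2$}{n-2} eigenvalues}

For $1\le k\le m-1$, we measure the gap after the $k$-th eigenvalue by
$$G_k=b_k-5b_{k+1}.$$
On the open set $\{G_k>1\}$, the orthogonal projection $P_k$ of $\re^n$ onto the eigenspaces of $\la_1,\dots,\la_k$ is smooth.

\begin{prop}\label{prop:jac}
We have $\Delta_gb\ge c|\na b|^2$ in the sense of distributions. Moreover, there is a locally bounded function $E\ge0$ such that
\begin{equation}\label{stab}
\int\vp^2E\,dv\le\int|\na\vp|^2dv
\end{equation}
for Lipschitz $\vp$ with compact support, and almost everywhere,
\begin{equation}\label{grad}
|\na b_i|^2\le CE\quad(i\le m),\qquad|\na P_k|^2\le Ce^{-G_k}E\quad\text{on }\{G_k>1\}.
\end{equation}
\end{prop}

The formula for $\Delta_gb$ and the Cauchy-Schwarz step below come from \cite{WY09a,WY14}. In \cite[Lemma 2.3]{WY14}, the eigenvalues in the sum are equal. We allow them to be far apart, and we keep the positive terms that control $\na P_k$.

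\begin{proof}
\textbf{Step 1: the formula.} Since $u$ is analytic, the multiplicities of the eigenvalues are locally constant on an open set of full measure. On that set the eigenvalues and eigenspaces are smooth. At one of its points, diagonalize $D^2u$ and put
$$h_{ijl}=u_{ijl}\sin\al_i\sin\al_j\sin\al_l .$$
Differentiating the eigenvector equation shows that $h_{ijl}=0$ whenever $i\ne j$ and $\la_i=\la_j$. We omit such terms throughout. It also gives
$$
\pd_l\la_i=u_{iil},\qquad\pd_{ll}\la_i=u_{iill}+2\sum_{j\ne i}\frac{u_{ijl}^2}{\la_i-\la_j}.
$$
Differentiating \eqref{slag} once and twice gives $\sum_jh_{jjl}=0$ and $\Delta_gu_{ii}=2(1+\la_i^2)\sum_{j,l}\la_jh_{ijl}^2$. Since $(1+\la_i\la_j)/(\la_i-\la_j)=\cot(\al_j-\al_i)$, we obtain
$$
|\na b_i|^2=\la_i^2\sum_lh_{iil}^2,\qquad
\Delta_gb_i=(1+\la_i^2)\sum_lh_{iil}^2+2\la_i\sum_{j\ne i}\cot(\al_j-\al_i)\sum_lh_{ijl}^2 .
$$
Summing over $i\le m$ yields $\Delta_gb=\sum_{i,j,l}c_{ij}h_{ijl}^2$, where $c_{ij}=c_{ji}$ and
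$$
c_{ij}=1+\la_i\la_j\quad(i,j\le m),\qquad c_{ij}=\la_i\cot(\al_j-\al_i)\quad(i\le m<j),\qquad c_{ij}=0\quad(i,j>m).
$$
We claim that
\begin{equation}\label{claim}
\Delta_gb\ge c\,\mathcal E,\qquad\mathcal E:=\sum_{i\le m}\Big(\la_i^2\sum_lh_{iil}^2+\la_i\al_m^3\sum_{j,l}h_{ijl}^2\Big).
\end{equation}

Only the coefficients $c_{in}$ can be negative. For $i\le m$, write
\begin{equation}\label{omega}
c_{in}=-\la_i\cot\omega_i,\qquad\omega_i:=\pi-\al_n+\al_i\ge\al_i+\sum_{j<n}\al_j\ge3\al_i .
\end{equation}
By convexity of the tangent, $\cot\omega\le q^{-1}\cot\al$ if $q\ge1$, $0<\al<\pi/2$ and $q\al\le\omega<\pi$. In particular, $\cot\omega_i\le\la_i/3$.

\head{Step 2: three distinct indices.} For $i<j<l$, the coefficient of $h_{ijl}^2$ is $2(c_{ij}+c_{il}+c_{jl})$. Note that $i\le m$. If $j\le m$, then $\omega_i\ge2\al_j$, so
$$
c_{ij}+c_{il}+c_{jl}\ge\la_i\la_j-\tfrac12\la_i\la_j-\tfrac13\la_j^2\ge\tfrac16\la_i\la_j .
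$$
If $(j,l)=(n-1,n)$, then $\omega_i\ge\al_{n-1}+\al_m$. Since $\cot'\le-1$,
$$
c_{ij}+c_{il}+c_{jl}=\la_i\big(\cot(\al_{n-1}-\al_i)-\cot\omega_i\big)\ge\la_i\al_m .
$$
In both cases, the coefficient is at least $c\la_i\al_m^3$.

\head{Step 3: repeated indices.} Fix $l$ and put $t_j=h_{jjl}$, so $\sum t_j=0$. The remaining terms of $\Delta_gb$ are the forms
$$Q_l=c_{ll}t_l^2+\sum_{j\ne l}(c_{jj}+2c_{jl})t_j^2 .$$
If $l>m$, then $c_{jl}\ge-\la_j^2/3$ for $j\le m$, so $Q_l\ge\frac13\sum_{j\le m}\la_j^2t_j^2$.

Now let $l\le m$. Then
$$
Q_l\ge\frac15\sum_{j\le m}\la_j^2t_j^2+2\la_lQ',\qquad Q':=\sum_{j<n}a_jt_j^2-\cot\omega_l\;t_n^2,
$$
where $a_l=\frac25\la_l$, $a_{n-1}=\cot(\al_{n-1}-\al_l)$, and $a_j=\la_j$ otherwise. Since $2\al_{n-1}+\al_m\le\pi$, every $a_j$ is at least $c\al_m$. We show that
\begin{equation}\label{Qp}
Q'\ge c\al_m^2\sum_{j<n}a_jt_j^2 .
\end{equation}
This is clear if $\omega_l\ge\pi/2$, so suppose $\omega_l<\pi/2$. Put $\beta_l=\frac52\al_l$, $\beta_{n-1}=\al_{n-1}-\al_l$, and $\beta_j=\al_j$ for the other $j<n$. By \eqref{omega},
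$$\sum_{j<n}\beta_j\le\omega_l-\tfrac12\al_l,\qquad1/a_j\le\tan\beta_j .$$
We have $\beta_m\ge\al_m$ and $\omega_l-\beta_m\ge\al_m/2$. The latter follows from the display if $l=m$, and from $\beta_l+\beta_{n-1}\ge\al_{n-1}$ if $l<m$. The inequality $\tan(s+t)\ge(1+st)(\tan s+\tan t)$, valid for $s,t\ge0$ with $s+t<\pi/2$, now gives
$$
\tan\omega_l\ge(1+\al_m^2/2)\big(\tan\beta_m+\tan(\omega_l-\beta_m)\big)\ge(1+\al_m^2/2)\sum_{j<n}1/a_j .
$$
By Cauchy-Schwarz, $t_n^2\le(\sum_{j<n}1/a_j)(\sum_{j<n}a_jt_j^2)$, and \eqref{Qp} follows. Since $t_n^2\le n\sum_{j<n}t_j^2$, we conclude that
$$Q_l\ge\frac15\sum_{j\le m}\la_j^2t_j^2+c\la_l\al_m^3\sum_{j=1}^nt_j^2 .$$
Together with Step 2, this proves \eqref{claim}.

\head{Step 4: conclusion.} The function $2b$ is the maximum of $\ln\det(g|_\Pi)$ over all $m$-planes $\Pi\subset\re^n$. So $b$ is locally semi-convex, and the singular part of its distributional Hessian is nonnegative. Hence \eqref{claim} holds for distributions. Also $|\na b|^2\le m\mathcal E$. Testing \eqref{claim} with $\vp^2$ and using Cauchy-Schwarz gives \eqref{stab}, with $E$ a small dimensional multiple of $\mathcal E$.

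The first bound in \eqref{grad} is immediate. On $\{G_k>1\}$, for $i\le k<j$, we have $\la_i-\la_j\ge e^{b_i}-e^{b_j}\ge e^{b_i}/2$. Therefore
$$
|\na P_k|^2=2\sum_{i\le k<j}\sum_l\frac{u_{ijl}^2\sin^2\al_l}{(\la_i-\la_j)^2}\le8e^{2b_{k+1}}\sum_{i\le k}\sum_{j,l}h_{ijl}^2\le\frac{Ce^{2b_{k+1}}}{\la_k\al_m^3}E .
$$
Finally, $\la_k\ge e^{b_k}/2$, and $\al_m\ge e^{-b_m}\ge e^{-b_{k+1}}$ because $k+1\le m$.
\end{proof}

We call a locally Lipschitz function $F$ \emph{admissible} if $|\na F|^2\le C_1E$ almost everywhere. Here $C_1=C_1(n)$ is fixed large enough to include $b_m$ and the functions \eqref{F} below. Let $p_0=1/(2\sqrt{C_1})$. Suppose $\zeta=\psi(F)$, where $\psi>0$ and $|\psi'|\le p_0\psi$. Put $\vp=\eta\zeta$ in \eqref{stab} and absorb the term containing $\na\zeta$. For Lipschitz $\eta$ with compact support, this gives
\begin{equation}\label{cacc}
\int\eta^2\zeta^2|\na F|^2dv\le C\int\zeta^2|\na\eta|^2dv .
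\end{equation}

\section{Weighted volume and small level sets}\label{sec:small}

We first bound the weighted volume of a unit piece of the graph, independently of $A$. The idea of gluing in a barrier is borrowed from the local bounds for Hessian measures of Trudinger-Wang \cite{TW97}. We apply it to the curvature measures of the graph of $u$, for which see also \cite{DWZ16}.

\begin{lemma}\label{lem:univ}
Assume \eqref{H}. For every $y_0\in\re^n$, we have $\int_{B_6}e^{-|y-y_0|}\mu\,dx\le C$.
\end{lemma}

\begin{proof}
By \eqref{conf} and \eqref{mass}, it suffices to bound $\int_{B_6}e^{-|y-y_0|}\sigma_k\,dx$ for $1\le k\le m$. Let $u_0=u-y_0\cdot x$. Fix a smooth convex function $\theta$ with $\theta(t)=|t|$ for $|t|\ge1$, and set
$$
w=\tfrac12\big(u_0+\psi+\theta(u_0-\psi)\big),\qquad\psi=L(|x|^2-40).
$$
For $L$ large, depending on $u_0$, we have $w=u_0$ on $B_6$ and $w=\psi$ near $\pd B_7$. The matrix $H=D^2w$ is a convex combination of $D^2u$ and $D^2\psi$, plus a nonnegative matrix. Hence $H\in\Gamma$.

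Let $W=\sqrt{1+|Dw|^2}$ and $X=Dw/W$. Then $DX=W^{-1}(H-X\otimes HX)$. Since $\sigma_k$ is affine in rank one directions, and $k\le m$,
$$
\sigma_k(DX)=\frac{\sigma_k(H)-\langle T_{k-1}HX,X\rangle}{W^k}=\frac{\sigma_k(H)+\langle T_kDw,Dw\rangle}{W^{k+2}}\ge\frac{\sigma_k(H)}{W^{k+2}}\ge0 .
$$
The integral of $\sigma_k(DX)$ over $B_7$ depends only on the boundary values of $X$. These are $X=\tau x$ for a constant $0<\tau<1/7$. Thus
$$
\int_{B_6}\frac{\sigma_k(D^2u)}{(1+|y-y_0|^2)^{(k+2)/2}}\,dx\le\int_{B_7}\sigma_k(DX)\,dx=\binom nk\tau^k|B_7|\le C.\qedhere
$$
\end{proof}

The next two lemmas are Moser and De Giorgi iterations. As in Bombieri-Giusti \cite{BG72}, the first starts from an arbitrarily small exponent. Let
$$D_r=\{x\in B_8:\ |x|^2+\rho^{-2}|y|^2<r^2\},\qquad\cB_r=\{x\in B_8:\ |x|^2+|y|^2<r^2\}.$$

\begin{lemma}\label{lem:moser}
Assume \eqref{H}, and let $1\le\rho\le A$ and $0<p\le\min(p_0,1/\rho)$. Let $F$ be admissible, with $\na F=0$ almost everywhere on $\{b_m<\ln\rho\}$. There is $\ep_0(n)>0$ such that for every $t$,
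$$
\int_{D_4}e^{-2p(t-F)_+}d\tilde v\le\ep_0\quad\Longrightarrow\quad\tilde v(\{F\ge t\}\cap D_2)\le e^{-p_0/p}.
$$
\end{lemma}

\begin{proof}
Put $p_j=\kappa^jp$, $r_j=2+2^{1-j}$, $\zeta_j=e^{-p_j(t-F)_+}$ and $I_j=\int_{D_{r_j}}\zeta_j^2\,d\tilde v$. Let $\eta$ be the function of $|(x,y/\rho)|$ that equals $1$ on $D_{r_{j+1}}$, vanishes outside $D_{r_j}$, and is linear in between. Then $|\tilde\na\eta|\le2^j$, and by \eqref{comp1},
$$|\na\eta|^2V\le4^j(\mu+n\rho^{-2}V)\le C4^j\rho^m\tilde V .$$
By \eqref{comp1} and \eqref{comp2}, $|\tilde\na F|^2\tilde V\le C\rho^{2-m}|\na F|^2V$. So if $p_j\le p_0$, then \eqref{cacc} gives
$$\int\eta^2\zeta_j^2|\tilde\na F|^2d\tilde v\le C4^j\rho^2I_j .$$
Lemma \ref{lem:sob} for $\eta\zeta_j$ now yields
$$I_{j+1}^{1/\kappa}\le C4^j(1+p_j^2\rho^2)I_j\le C(2\kappa)^{2j}I_j .$$
Let $J$ be the first index with $p_J>p_0$. Iterating gives $I_J\le(C_*I_0)^{\kappa^J}$, where $C_*$ depends only on $n$. Take $\ep_0=1/(eC_*)$. Then $I_J\le e^{-\kappa^J}\le e^{-p_0/p}$, and $\zeta_J=1$ on $\{F\ge t\}$.
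\end{proof}

\begin{lemma}\label{lem:dg}
Assume \eqref{H}. There is $\ep_1(n)>0$ such that $v(\{b>t\}\cap\cB_2)\le\ep_1$ implies $b(0)\le t+1$.
\end{lemma}

\begin{proof}
Let $t_j=t+1-2^{-j}$, $r_j=1+2^{-j}$ and $v_j=v(\{b>t_j\}\cap\cB_{r_j})$. Put $f=\min(1,2^{j+1}(b-t_j)_+)$. Let $\eta$ be a cutoff between $\cB_{r_{j+1}}$ and $\cB_{r_j}$ with $|\na\eta|\le2^{j+1}$. Testing $\Delta_gb\ge c|\na b|^2$ with $\eta^2f$ gives
$$
2^{-j-1}\int\eta^2|\na f|^2dv=\int\eta^2\langle\na f,\na b\rangle dv\le C\int f|\na\eta|^2dv\le C4^jv_j .
$$
Lemma \ref{lem:sob}, with $\rho=1$ and $\vp=\eta f$, gives $v_{j+1}\le(C8^jv_j)^\kappa$. So $v_j\to0$ if $v_0$ is small enough. By continuity, $b\le t+1$ on $\cB_1$.
\end{proof}

\section{Transport at an eigenvalue gap}

We now show that a gap much larger than $M$ occupies very little volume. The sharp gradient bound is needed only in the direction of travel. In the other directions, a polynomial bound is enough.

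\begin{prop}\label{prop:gap}
Assume \eqref{H} with $A=M^q$, where $q\ge1$. Let $Z\subset\re^n$ be a subspace such that $|y\cdot\xi|\le M$ for all unit $\xi\in Z$. Suppose $Z$ contains the eigenvectors of $\la_1$ at each point where $b_1>M$. If $M\ge M_0(n,q)$, then
$$
v(\{G_k>CM\}\cap\cB_2)\le e^{-M^{1/4}},\qquad1\le k\le m-1 .
$$
\end{prop}

\begin{proof}
Let $\Lambda=e^{M^{1/4}}$. We repeatedly use that $v(B_6)\le CM^{qn}$, by \eqref{poin}, and that $M$ is large.

\head{Step 1: selecting a direction.} Fix a unit vector $\xi\in Z$. Define
\begin{equation}\label{F}
F=\Big(\min(G_k,M^2)-M-\Lambda|\xi-P_k\xi|\Big)_+
\end{equation}
on $\{G_k>1\}$, and $F=0$ elsewhere. Then $0\le F\le M^2$, and $F$ vanishes on $\{G_k\le M\}$. So $F$ is locally Lipschitz. It is admissible by \eqref{grad}, because $\Lambda^2e^{-M}\le1$.

Let $Y=(0,\xi)\in\re^n\times\re^n$. The part of $Y$ tangent to the graph is $\na(y\cdot\xi)$, which is divergence free. If $e_i$ are orthonormal eigenvectors of $D^2u$, the normal part satisfies
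$$|Y^\perp|^2=\sum_i\langle\xi,e_i\rangle^2\sin^2\al_i\le e^{-2b_k}+|\xi-P_k\xi|^2 .$$
Consequently,
\begin{equation}\label{normal}
|Y^\perp|\le2M^2/\Lambda\qquad\text{on }\{F>0\}.
\end{equation}

\head{Step 2: the moving weight.} Fix $\eta\in C_c^\infty(B_6)$ with $0\le\eta\le1$ and $\eta=1$ on $B_4$. Let
$$
\chi_s(x,y)=\eta(x)^2\exp\big(-\sqrt{1+|y-s\xi|^2}\,\big),\qquad\Psi(z)=p_0^{-1}\ln(1+e^{p_0z}).
$$
Then $0<\Psi'<1$, $0<\Psi''\le p_0\Psi'$, and $z_+\le\Psi(z)\le\min(z_++C,\,Ce^{p_0z})$. Define
$$
I(t,s)=\int\Psi(F-t)\chi_s\,dv,\qquad N(t,s)=\int\Psi'(F-t)\chi_s\,dv=-\pd_tI .
$$
Apply \eqref{cacc} with the cutoff $\sqrt{\chi_s}$ and $\zeta=\sqrt{\Psi'(F-t)}$. We have
$$|\na\sqrt{\chi_s}|^2\le2|\na\eta|^2e^{-|y-s\xi|}+\chi_s/2 .$$
Lemma \ref{lem:univ} bounds the integral of the first term, so
\begin{equation}\label{energy}
\int\Psi'(F-t)|\na F|^2\chi_s\,dv\le C(1+N).
\end{equation}

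\head{Step 3: the transport inequality.} Let $\bar D$ denote the gradient in $\re^{2n}$. On the graph,
$$\pd_s\chi_s=-\bar D\chi_s\cdot Y=-\langle\na\chi_s,\na(y\cdot\xi)\rangle-\bar D\chi_s\cdot Y^\perp .$$
Integrating the tangential term by parts gives
$$
\pd_sI=\int\Psi'(F-t)\langle\na F,\na(y\cdot\xi)\rangle\chi_s\,dv-\int\Psi(F-t)\,\bar D\chi_s\cdot Y^\perp\,dv .
$$
The first integral is at most $C(1+N)$ in absolute value, by \eqref{energy} and Cauchy-Schwarz. Suppose $t\ge M$. On $\{F=0\}$ we have $\Psi(F-t)\le Ce^{-p_0M}$, and on $\{F>0\}$ we have \eqref{normal}. So the second integral is at most $CM^{qn}(e^{-p_0M}+M^4/\Lambda)\le1$ in absolute value. Thus, for a constant $C_2=C_2(n)$,
\begin{equation}\label{transport}
|\pd_sI|\le C_2(1-\pd_tI)\qquad\text{for }t\ge M .
\end{equation}

Put $t_0=(1+2C_2)M$. By \eqref{transport},
$$\frac d{ds}I(t_0-C_2s,s)\ge-C_2\qquad\text{for }0\le s\le2M .$$
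At $s=2M$ we have $|y-s\xi|\ge M$ on the whole graph, so $I(M,2M)\le CM^{2+qn}e^{-M}\le1$. Hence $I(t_0,0)\le CM$. Since $\chi_0\ge e^{-5}$ on $\cB_4$,
\begin{equation}\label{L1}
\int_{\cB_4}(F-t_0)_+\,dv\le CM .
\end{equation}

\head{Step 4: summing over directions.} By \eqref{L1}, we can fix $K=K(n)$ so that
$$v(\{F>t_0+KM\}\cap\cB_4)\le\ep_0/2 .$$
Take $t=t_0+(K+1)M$, $p=M^{-1/2}$ and $\rho=1$. The integral in Lemma \ref{lem:moser} is at most $\ep_0/2+CM^{qn}e^{-2\sqrt M}\le\ep_0$. Therefore
\begin{equation}\label{onedir}
v(\{F\ge t\}\cap\cB_2)\le e^{-p_0\sqrt M}.
\end{equation}

The number $t$ does not depend on $\xi$, and $t+M+1\le M^2$ for large $M$. Choose a $\Lambda^{-1}$-net in the unit sphere of $Z$ with at most $C\Lambda^n$ elements. Suppose $G_k(x)\ge t+M+1$. Then $b_1(x)>M$, so some $\xi$ in the net is within $\Lambda^{-1}$ of a unit eigenvector of $\la_1(x)$. For this $\xi$, we have $|\xi-P_k(x)\xi|\le\Lambda^{-1}$, and so $F(x)\ge t$. Summing \eqref{onedir} over the net bounds the volume of such points in $\cB_2$ by $C\Lambda^ne^{-p_0\sqrt M}\le e^{-M^{1/4}}$.
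\end{proof}

\section{Compression for \texorpdfstring{$n-2$}{n-2} large eigenvalues}\label{sec:top}

It remains to control $b_m$. Where $b_m$ is large, $\sigma_m$ dominates the lower order terms in $\mu$. We can then use the integration by parts of \cite{WY14} once, instead of $m$ times.

\begin{prop}\label{prop:top}
Assume \eqref{H} with $A=M\ge M_0(n)$. Then
$$v(\{b_m>CM\}\cap\cB_2)\le M^ne^{-p_0M}.$$
\end{prop}

\begin{proof}
Let $1\le K\le M$. The constants below do not depend on $K$. By Proposition \ref{prop:jac} and \eqref{mass},
\begin{equation}\label{bm}
\int_{B_6}|\na b_m|^2dv\le CM^m .
\end{equation}

\head{Step 1: the weighted volume.} Let $\psi=\min\big(1,(b_m-KM)_+/(KM)\big)$, and let $\eta$ be a cutoff between $B_5$ and $B_6$. For $k\le m-1$, we have $\sigma_k\le Ce^{b-b_m}$. So \eqref{eb} and \eqref{mass} give
\begin{equation}\label{lower}
M\int_{B_6}\psi\sigma_k\,dx\le CMe^{-KM}M^m\le CM^m/K,\qquad k\le m-1 .
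\end{equation}
When $D^2u$ is diagonal, the $i$-th entry of $T_{m-1}$ times $\sqrt{1+\la_i^2}$ is at most $Ce^b$. Hence $|T_{m-1}D\psi|\le C\mu|\na\psi|$. Integrating $m\sigma_m=\operatorname{div}(T_{m-1}Du)$ against $\eta\psi$, we get
$$
\int\eta\psi\sigma_m\,dx\le\frac CK\int_{B_6}|\na b_m|\mu\,dx+CM\int_{B_6}\psi\sigma_{m-1}\,dx\le\frac{CM^m}K .
$$
For the last inequality we used Cauchy-Schwarz with $\mu\le nV$, then \eqref{mass}, \eqref{bm} and \eqref{lower}. The term $\delta\sigma_{n-1}$ in \eqref{conf} has integral at most $C/M\le CM^m/K$. Therefore
\begin{equation}\label{musmall}
\int_{\{b_m>2KM\}\cap B_5}\mu\,dx\le CM^m/K .
\end{equation}

\head{Step 2: the volume.} Apply \eqref{poin} to $\vp=\eta\min\big(1,(b_m-2KM)_+/(KM)\big)$, where $\eta$ is now a cutoff between $B_4$ and $B_5$. By \eqref{musmall} and \eqref{bm},
\begin{equation}\label{vsmall}
v(\{b_m>3KM\}\cap B_4)\le CM^2\Big(\frac{M^m}K+\frac{M^m}{K^2M^2}\Big)\le\frac{CM^n}K .
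\end{equation}

\head{Step 3: iteration on the compressed graph.} Take $\rho=M$. By \eqref{comp2}, \eqref{musmall} and \eqref{vsmall},
$$\tilde v(\{b_m>3KM\}\cap B_4)\le C/K .$$
Also $\tilde v(B_4)\le C$. This follows from $\tilde V\le\sum_kM^{-k}|\sigma_k|$ and $|\sigma_n|\le V$, using \eqref{mass} and \eqref{poin}.

Let $F=\max(b_m,\ln M)$, $p=1/M$ and $t=4KM$. Then
$$\int_{D_4}e^{-2p(t-F)_+}d\tilde v\le C/K+Ce^{-2K}.$$
Fix $K=K(n)$ so that this is at most $\ep_0$, and take $M_0\ge\max(K,1/p_0)$. Lemma \ref{lem:moser} gives $\tilde v(\{b_m\ge t\}\cap D_2)\le e^{-p_0M}$. Since $\cB_2\subset D_2$ and $V\le M^n\tilde V$, the proof is complete.
\end{proof}

\section{Proof of the Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $u$ by $-u$ if needed, write $\Theta=(n-2)\pi/2+\delta$ with $0\le\delta<\pi$. Let $M=M_0+16\|Du\|_{L^\infty(B_R)}/R$, where $M_0=M_0(n)$ is large. Pass to $(8/R)^2u(Rx/8)$ and subtract a linear function. Then $u$ is defined on $B_8$, $Du(0)=0$ and $|Du|\le M$. Since $\la_1\ge|\la_n|$, it suffices to show that $b_1(0)\le CM$.

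\head{Step 1: almost critical phases.} Suppose $n\ge3$ and $\delta\le M^{-n}$. Then \eqref{H} holds with $A=M$. Apply Proposition \ref{prop:top}, and Proposition \ref{prop:gap} with $q=1$ and $Z=\re^n$. Outside a subset of $\cB_2$ of volume at most $\ep_1$, we obtain
\begin{equation}\label{chain}
b_m\le CM,\qquad b_k\le5b_{k+1}+CM\quad(1\le k\le m-1).
\end{equation}
These inequalities imply $b\le CM$ outside the same subset. By Lemma \ref{lem:dg}, $b_1(0)\le b(0)\le CM$.

\head{Step 2: adding two variables.} Suppose $n\ge2$ and $\delta>M^{-n}$. On $B_8\subset\re^n\times\re^2$, define
$$U(x,z)=u(x)+\tfrac12\cot(\delta/2)|z|^2 .$$
The two new angles equal $\delta/2$. By \eqref{angles}, $U$ has exactly critical phase in dimension $n+2$. Since $\cot(\delta/2)\le2M^n$, it satisfies \eqref{H} with $A=M^{n+1}$.

Where $b_1(D^2U)>M$, the largest eigenvalue of $D^2U$ exceeds $\cot(\delta/2)$, so its eigenvectors lie in $Z=\re^n\times\{0\}$. Thus Proposition \ref{prop:gap} applies to $U$, in which case $m=n$.

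The first inequality in \eqref{chain} now holds everywhere. Indeed, each angle of $u$ is less than $\pi-\delta$, so $D^2u\ge\cot(\pi-\delta)I$. With $|Du|\le M$, this forces $\pi-\delta\ge c/M$. The largest angle of $u$ is at least $(\pi-\delta)/n$, so $\la_n(D^2u)\le CM$. The $n$-th largest eigenvalue of $D^2U$ is therefore at most $\max(CM,2M^n)$, and $b_m(D^2U)\le C\ln M$. As in Step 1, Lemma \ref{lem:dg} gives $b_1(D^2U(0))\le CM$, which bounds $D^2u(0)$.

\head{Step 3: almost harmonic functions.} The remaining case is $n=2$ and $\delta\le M^{-2}$. If $\delta=0$, then $u$ is harmonic and $|D^2u(0)|\le CM$. Otherwise, use the Lewy-Yuan rotation \cite{Y02}, $\bar x+i\bar y=e^{-i\delta/2}(x+iy)$. Since $D^2u\ge-\cot\delta\,I$,
$$
D\bar x=\cos(\delta/2)I+\sin(\delta/2)D^2u\ge\frac{\sin(\delta/2)}{\sin\delta}I\ge\tfrac12I .
$$
So the rotated surface is a gradient graph over a domain containing $B_4$. Its phase is zero, so $\bar y$ is harmonic in $\bar x$. Also $|\bar y|\le M+8$. Hence $\cot(\al_1+\delta/2)\le CM$ at the origin. This gives $\al_1\ge c/M-M^{-2}\ge c/(2M)$, and $\la_1(0)\le CM$.

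\head{Step 4: the oscillation.} We have proved \eqref{main}. For $|\Theta|\ge(n-2)\pi/2$, Warren-Yuan \cite[Theorem 1.3]{WY10} proved that $\max_{B_1}|Du|\le C(n)(1+\osc_{B_3}u)$. Rescale to $R=3$ and apply \eqref{main} on $B_1$ to get the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cvx}]
Rescale to $R=2$. Constants now depend on $n$ and $K$.

\head{Step 1: uniformly elliptic coordinates.} Let $U=u+(K+1)|x|^2/2$, so $D^2U\ge I$ and $|DU|\le CM$. The map $p=DU(x)$ is a distance increasing diffeomorphism. Its image contains $B_1(p)$ for each $p\in DU(B_1)$. The coordinates $p_i$ are harmonic, and in them the metric has eigenvalues $(1+\la_i^2)/(\la_i+K+1)^2\in[c,C]$. So $\Delta_g$ is a uniformly elliptic operator without lower order terms.

The Jacobi inequality says that $w=1/a$ is a positive supersolution. The weak Harnack inequality \cite[Theorem 9.22]{GT} gives an exponent $\ep>0$ such that
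\begin{equation}\label{wh}
\|w\|_{L^\ep(B_{1/2}(p))}\le C\inf_{B_{1/2}(p)}w,\qquad p\in DU(B_1).
\end{equation}
In particular, $\inf_{B_{1/2}(p')}w\le C\inf_{B_{1/2}(p)}w$ for $p,p'\in DU(B_1)$ with $|p-p'|\le1/4$.

\head{Step 2: a short chain.} Given $x_0\in B_{1/2}$, solve $\dot p=x_0-x(p)$ with $p(0)=DU(0)$. Then
$$\frac d{dt}|x-x_0|^2=-2\big\langle(D^2U)^{-1}(x-x_0),\,x-x_0\big\rangle .$$
So $x(t)$ stays in $\overline{B_{|x_0|}(x_0)}\subset B_1$ and converges to $x_0$. The curve $p(t)$ is a gradient flow line of the convex function
$$f(p)=\max_{|x|\le3/2}\big(p\cdot(x-x_0)-U(x)\big).$$
For $t\le t'$, convexity gives $\frac12\frac d{dt}|p(t)-p(t')|^2\le f(p(t'))-f(p(t))\le0$. A curve for which $|p(t)-p(t')|$ is nonincreasing in $t\le t'$ is called self-contracted. In $\re^n$, its length is at most $C(n)$ times its diameter \cite{MP91,DDDL15}. Thus $DU(0)$ is joined to $DU(x_0)$ inside $DU(B_1)$ by a curve of length at most $CM$.

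\head{Step 3: conclusion.} Apply Step 1 at $CM$ points along this curve. It gives
$$\|w\|_{L^\ep(B_{1/2}(DU(x_0)))}\le e^{CM}w|_{x=0}.$$
At most $CM^n$ such balls cover $DU(B_{1/2})$, and $\det D^2U\ge1$. Hence
$$\Big(\int_{B_{1/2}}w^\ep\,dx\Big)^{1/\ep}\le e^{CM}w|_{x=0}.$$
On the other hand, $\int_{B_{1/2}}|D^2u|\,dx\le C\int_{B_{1/2}}\Delta U\,dx\le CM$. So $|D^2u|\le CM$ on half of $B_{1/2}$, and there $w\ge1/\max_{|H|\le CM}a(H)$. This proves the first assertion.

For convex solutions, $a=V^{1/n}$ has a Jacobi inequality by \cite[Proposition 2.1]{CWY09}. Therefore $|D^2u(0)|\le CV(0)\le(CMe^{CM})^n$, which gives \eqref{main}.
\end{proof}

\end{document}
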